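\documentclass[11pt,a4paper,reqno]{amsart}

\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage[T1]{fontenc}

\newcommand\Fq{{\mathbf{F}_q}}
\newcommand\Fpi{{\mathbf{F}_\pi}}
\newcommand\G{\mathbf{G}}
\newcommand\M{\mathcal{M}}
\renewcommand\P{\mathcal{P}}
\newcommand\A{\mathcal{A}}
\newcommand\B{\mathcal{B}}
\renewcommand\O{\mathcal{O}}
\newcommand\E{\mathbf{E}}
\newcommand\Sk{\mathfrak{S}_k}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Res}{Res}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{conjecture}{Conjecture}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\begin{document}

\title{Long configurations of irreducible polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
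We show that over any finite field $\Fq$, the irreducible polynomials of large degree $N$ contain the expected number of configurations $\{f+Pg:\deg P<k\}$, uniformly for $q^k\le \log_2N-4\log_2\log_2N$. The proof rests on an estimate for the Gowers norms of the M\"obius function which is sharp in every order: the $U^s$ norm tends to zero if and only if $2^s=o(N)$.
\end{abstract}

\maketitle

\section{Introduction}

The Green-Tao theorem \cite{gt} has the following counterpart for polynomials over a finite field, due to L\^e \cite{le}. By a \emph{$k$-configuration} we mean a set $\{f+Pg:\deg P<k\}\subset\Fq[t]$ with $g\neq0$. It has $K=q^k$ elements.

\begin{theorem}[L\^e]\label{Le}
For every $k$, the irreducible polynomials in $\Fq[t]$ contain a $k$-configuration, and so does each of their subsets of positive relative upper density.
\end{theorem}

Kai \cite{kai} extended this to affine curves. Both proofs proceed by transference, and give no asymptotic formula. The question of where the first $k$-configuration occurs is explicitly left aside in \cite{le}. In the integers, the original transference argument places the first progression of $K$ primes below an exponential tower of height seven \cite{gt-bound}. The recent quantitative theorems of \cite{tw} and \cite{oa} concern progressions of fixed length in the integers.

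Asymptotic formulas come from Gowers uniformity of the M\"obius function $\mu$, as in \cite{gt-linear}. In $\Fq[t]$, Bienvenu and L\^e \cite{bl} bounded the correlation of $\mu$ with linear and quadratic phases. Meilin \cite{meilin} treated phases of any fixed degree under a restriction on the characteristic, and deduced asymptotics for linear equations in irreducible polynomials. Mili\'cevi\'c and Ran{\dj}elovi\'c \cite{mr} obtained a power saving for phases of degree less than the characteristic. A $k$-configuration involves phases of degree $K-2$, which is at least the characteristic once $k\ge2$.

We will let $k$ grow with the degree. Let $\P_N$ be the set of monic irreducible polynomials of degree $N$. If $N>k$ and $\P_N$ contains a $k$-configuration, then $g$ is divisible by every irreducible polynomial of degree at most $k$, hence by $t^{K}-t$. Thus $K\le N$. The Hardy-Littlewood heuristic suggests that this is close to the truth:

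\begin{conjecture}\label{conj}
The largest $k$ such that $\P_N$ contains a $k$-configuration is $(1+o(1))\log_qN$.
\end{conjecture}

For $f\in\P_N$, let $r_k(f)$ be the number of $g\ne0$ such that $f+Pg\in\P_N$ whenever $\deg P<k$. Its predicted value is
\[
\overline r_k=\Sk\frac{q^{N-k+1}}{N^{K-1}},\qquad
\Sk=\prod_\pi\Big(1-\frac{\min(K,|\pi|)-1}{|\pi|}\Big)\Big(1-\frac1{|\pi|}\Big)^{1-K},
\]
where $\pi$ runs over the monic irreducible polynomials and $|\pi|=q^{\deg\pi}$. Our main result is the following.

\begin{theorem}[Long configurations]\label{main}
For every prime power $q$ there are constants $c,C>0$ with the following property. Let $k\ge1$, $K=q^k$ and $N\ge CK^32^K$, and put $\eta=q^{-cN/(K2^K)}$. Then $\P_N$ contains a $k$-configuration. More precisely:
\begin{enumerate}
\item $\displaystyle\sum_{f\in\P_N}|r_k(f)-\overline r_k|\le\eta\,\overline r_k\,|\P_N|$.
\item If $\A\subset\P_N$ has $\delta|\P_N|$ elements, then some $k$-configuration in $\P_N$ has at least $(\delta-2\eta)K$ elements in $\A$.
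\end{enumerate}
\end{theorem}

So the first $k$-configuration occurs in degree at most $(2+o(1))^{K}$, and for fixed $k$ we have an asymptotic formula with a power saving. The proof uses neither Szemer\'edi's theorem nor an inverse theorem for the Gowers norms. Combined with Szemer\'edi's theorem in $\Fq[t]$, part (2) gives back all of Theorem \ref{Le}.

The main ingredient is an estimate for $\mu$ on the set $\M_N$ of monic polynomials of degree $N$.

\begin{theorem}[Gowers norms of the M\"obius function]\label{mobius}
There are constants $c,C>0$, depending only on $q$, such that for all $N\ge1$ and all $s\ge2$,
\[
2^{-1/2}q^{-N/2^s}\le\|\mu\|_{U^s(\M_N)}\le Cq^{-cN/2^s}.
\]
In particular, $\|\mu\|_{U^s(\M_N)}=o(1)$ if and only if $2^s=o(N)$.
\end{theorem}

We do not prove Conjecture \ref{conj}: Theorem \ref{main} reaches only $k=\log_q\log N-O(1)$. However, the Gowers norm that controls $k$-configurations is $U^{K-1}$, and by Theorem \ref{mobius} this norm of $\mu$ is not small once $2^K\gg N$. Apart from the factor $K^3$, Theorem \ref{main} therefore covers the whole range in which this norm can be used.

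\section{Outline of the proof and notation}

\subsection{Notation}
The field $\Fq$ is fixed, and $p$ is its characteristic. Implied constants, and the positive constants $c$ and $C$, depend only on $q$ and may change from line to line. They never depend on $k$, $s$ or $N$.

We write $\G_N$ for the additive group of polynomials of degree less than $N$, so that $\M_N=t^N+\G_N$. Divisors are monic, and a \emph{prime} is a monic irreducible polynomial. For a prime $\pi$ we put $\Fpi=\Fq[t]/(\pi)$. We will use the standard bounds $q^j/(2j)\le|\P_j|\le q^j/j$. The symbol $\E$ denotes an average, and $L^1$ and $L^2$ norms are normalized as averages.

The von Mangoldt function is $\Lambda(f)=-\sum_{a\mid f}\mu(a)\deg a$. On $\M_N$ we will use its two variants
\[
\Lambda_0=N1_{\P_N},\qquad
\Lambda_R(f)=-\sum_{a\mid f,\ \deg a\le R}\mu(a)\deg a,\qquad R=\lfloor N/(2K)\rfloor.
\]
The variable $g$ ranges over $\G_{N-k+1}$ and the index $P$ over $\G_k$. Thus $f+Pg\in\M_N$ whenever $f\in\M_N$. In every statement involving $k$ we assume that $N\ge CK^32^K$, with $C$ sufficiently large.

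\subsection{Outline of the proof}
By Pellet's formula, $\mu$ behaves like a character modulo $F'$ on the polynomials that have the same derivative as $F$. This phenomenon was studied by Conrad, Conrad and Gross \cite{ccg}, who also treated characteristic $2$ by means of $2$-adic lifts. It underlies the work of Sawin and Shusterman \cite{ss} on the Chowla and twin prime conjectures, in which the resulting short character sums are estimated for large $q$.

We estimate such sums for every $q$, but only when $F'$ factors conveniently. The tool is the van der Corput method for composite moduli of Heath-Brown \cite{hb} and Graham and Ringrose \cite{gr}. This handles a positive proportion of all $F$. To reach the others we use the relation $\mu(f)=-\mu(bf)$ for primes $b\nmid f$. We show that for all $f$ outside an exponentially small set, $(bf)'$ factors conveniently for a positive proportion of the primes $b$ of a suitable degree. The idea of averaging over prime dilates is familiar from the Daboussi-K\'atai criterion \cite{katai}, though here we multiply by $b$ instead of extracting a divisor. The order $s$ enters only through a single extraction of a $2^s$-th root, which is why Theorem \ref{mobius} is sharp.

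Following the scheme of \cite{gt-linear}, we then replace $\Lambda_0$ by $\Lambda_R$, keeping track of the dependence on $K$.

\begin{theorem}[Comparison]\label{comparison}
We have
\[
\E_{f\in\P_N}\Big|\E_g\prod_{P\ne0}\Lambda_0(f+Pg)-\E_g\prod_{P\ne0}\Lambda_R(f+Pg)\Big|\le N^{O(K)}q^{-cR/2^K}.
\]
\end{theorem}

The correlations of $\Lambda_R$ are computed in the manner of Goldston and Y{\i}ld{\i}r{\i}m (compare \cite{gt}, \cite{le}).

\begin{theorem}[Main term]\label{GY}
We have $\Sk\ge\exp(-O(K))$, and for every $f\in\P_N$,
\[
\Big|\E_g\prod_{P\ne0}\Lambda_R(f+Pg)-\Sk\Big|\le\exp(O(K^3))\,q^{-R/8}.
\]
\end{theorem}

\begin{proof}[Proof of Theorem \ref{main} using Theorems \ref{comparison} and \ref{GY}]
For $f\in\P_N$ we have
\[
\E_g\prod_{P\ne0}\Lambda_0(f+Pg)=\Sk\,\frac{r_k(f)+1}{\overline r_k},
\]
where the $1$ comes from $g=0$. Hence
\[
\E_{f\in\P_N}\Big|\frac{r_k(f)}{\overline r_k}-1\Big|
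\le N^{O(K)}q^{-cR/2^K}+\exp(O(K^3))q^{-R/8}+N^{O(K)}q^{-N}.
\]
Now $R\ge N/(4K)$. By taking $C$ large we can make $R/2^K$ exceed any prescribed multiple of $K\log N$, and $R$ exceed any prescribed multiple of $K^3$. This proves (1). Since $\eta<1$, it follows that $r_k$ is not identically zero.

The set of pairs $(f,g)$ which define a $k$-configuration in $\P_N$ is invariant under $(f,g)\mapsto(f+Pg,g)$ for each $P\in\G_k$. On average over this set, the proportion of the configuration that lies in $\A$ is therefore
\[
\frac{\sum_{f\in\A}r_k(f)}{\sum_{f\in\P_N}r_k(f)}\ge\frac{\delta-\eta}{1+\eta}\ge\delta-2\eta .
\]
This proves (2).
\end{proof}

\begin{remark}
To recover Theorem \ref{Le}, let $\A$ have positive relative upper density. Then there is $\delta>0$ such that, for infinitely many $N$, some scalar multiple $\A'$ of $\A$ contains at least a proportion $\delta$ of $\P_N$. Given $j$, Szemer\'edi's theorem in $\Fq[t]$ \cite[Proposition 1]{le} provides $k$ such that every subset of $\G_k$ of density at least $\delta/2$ contains a $j$-configuration. For large $N$, part (2) gives $f$ and $g\neq0$ such that $\{P\in\G_k:f+Pg\in\A'\}$ is such a subset. The map $P\mapsto f+Pg$ takes $j$-configurations to $j$-configurations, and so does multiplication by a non-zero scalar.
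\end{remark}

Section \ref{S3} collects facts about Gowers norms. In Section \ref{S4} we estimate $\mu$ on polynomials with a fixed derivative, and in Section \ref{S5} we construct a weight that detects suitable derivatives. Theorem \ref{mobius} is proved in Section \ref{S6}. Sections \ref{S7} and \ref{S8} contain the proofs of Theorems \ref{GY} and \ref{comparison}.

\section{Gowers norms}\label{S3}

For a function $\phi$ on a finite abelian group $G$, put $\Delta_h\phi(x)=\phi(x+h)\overline{\phi(x)}$ and
\[
\|\phi\|_{U^s(G)}^{2^s}=\E_{x,h_1,\dots,h_s\in G}\,\Delta_{h_1}\cdots\Delta_{h_s}\phi(x).
\]
On a coset of a group the norm is defined by translation. The following facts are standard (see \cite[Chapter 11]{tv} and \cite[Appendix B]{gt-linear}). The quantity $\|\phi\|_{U^s}$ satisfies the triangle inequality and is non-decreasing in $s$, and $\|\phi\|_{U^1}=|\E\phi|$. For $s\ge2$ it is unchanged when $\phi$ is multiplied by a character. If $|w_i|\le1$ and $w_i$ does not depend on $y_i$, then
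\begin{equation}\label{box}
\Big|\E_{\mathbf y\in G^s}\,\phi(y_1+\dots+y_s)\prod_{i=1}^sw_i(\mathbf y)\Big|\le\|\phi\|_{U^s(G)}.
\end{equation}

\begin{lemma}\label{gowers}
Let $\phi$ be a real function on $G$, and let $H,H_1,\dots,H_r$ be subgroups of $G$.
\begin{enumerate}
\item If $|\phi|\le M$ with $M\ge1$, then $\|\phi\|_{U^s(G)}\le M\|\phi\|_1^{1/2^s}$.
\item $\|\phi\|_{U^s(G)}^{2^s}\le\E_{x\in G}\|\phi\|_{U^s(x+H)}^{2^s}$.
\item If $s\ge2$, then $\|\phi\|_{U^s(x+H)}\le[G:H]\,\|\phi\|_{U^s(G)}$ for every $x$.
\item Suppose that $\phi=\phi_0\phi_1\cdots\phi_r$, where $\phi_i:G\to[-1,1]$, and $\phi_i$ is $H_i$-invariant for $i\ge1$. Then
\[
\|\phi\|_{U^s(G)}^{2^{s+r}}\le\E_{\mathbf h}\big|\E_{x\in G}\Delta_{h_1}\cdots\Delta_{h_{s+r}}\phi_0(x)\big|,
\]
where $\mathbf h$ ranges over $G^s\times H_1\times\dots\times H_r$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), bound all but one of the $2^s$ factors by $M$.

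For (2), note that for any real function $\psi$,
\[
\E_{x,h\in G}\Delta_h\psi(x)=|\E\psi|^2\le\E_{x\in G}|\E_{h\in H}\psi(x+h)|^2=\E_{x\in G,\,h\in H}\Delta_h\psi(x).
\]
Use this to restrict $h_1,\dots,h_s$ to $H$, one at a time.

For (3), we have $\|\phi\|_{U^s(x+H)}^{2^s}=[G:H]^{s+1}\|\phi1_{x+H}\|_{U^s(G)}^{2^s}$. Since $1_{x+H}$ is an average of unimodular multiples of characters, $\|\phi1_{x+H}\|_{U^s(G)}\le\|\phi\|_{U^s(G)}$. Finally $s+1\le2^s$.

For (4), let $\psi_0,\dots,\psi_r$ satisfy the same hypotheses as the $\phi_i$. Shifting by $H_r$ and applying the Cauchy-Schwarz inequality, we get
\[
|\E\,\psi_0\cdots\psi_r|^2\le\E_{h\in H_r}\E_{x\in G}\prod_{i<r}\Delta_h\psi_i(x).
\]
By induction and Jensen's inequality,
\[
|\E\,\psi_0\cdots\psi_r|^{2^r}\le\E_{h'_i\in H_i}\big|\E_x\Delta_{h'_1}\cdots\Delta_{h'_r}\psi_0(x)\big|.
\]
Apply this to $\psi_i=\Delta_{h_1}\cdots\Delta_{h_s}\phi_i$, average over $h_1,\dots,h_s\in G$, and use Jensen's inequality again.
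\end{proof}

\section{The M\"obius function on polynomials with a fixed derivative}\label{S4}

Put $e=p$ if $p$ is odd, and $e=8$ if $p=2$. In this section and the next, $n$ is a sufficiently large integer not divisible by $p$, and
\[
m=\lfloor n/e\rfloor.
\]
The map $v\mapsto v^e$ is additive and injective. If $F\in\M_n$ and $v\in\G_m$, then $F+v^e$ lies in $\M_n$ and has derivative $F'$. We write $F^{[2]}$ for the second Hasse derivative of $F$, that is, the coefficient of $y^2$ in $F(t+y)$.

\begin{definition}\label{good}
A polynomial $F\in\M_n$ is \emph{good} if there are a prime $\pi$ and a factorization $F'=nC_0C_1\cdots C_r$, with the $C_i$ monic and $r\le4e+1$, such that:
\begin{enumerate}
\item $m/10\le\deg\pi\le11m/10$;
\item $\pi\nmid C_i$ and $\deg C_i\le4m/5$ for $i\ge1$;
\item if $p$ is odd, then $C_0=\pi$;
\item if $p=2$, then $C_0=\pi^2$, the $C_i$ are pairwise coprime, and $\pi\nmid F^{[2]}$.
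\end{enumerate}
\end{definition}

For odd $p$, let $\chi_\pi$ be the quadratic character of $\Fpi$. For $p=2$, let $\psi_\pi(x)=(-1)^{\Tr x}$, where $\Tr$ is the trace to $\mathbf F_2$. Call a function on $\Fpi$ \emph{basic} if it has the form
\[
x\mapsto\pm\chi_\pi(x+\rho)\quad(p\text{ odd}),\qquad
x\mapsto\pm\psi_\pi\Big(\frac{\alpha}{x+\rho}\Big)\quad(p=2,\ \alpha\ne0),
\]
with the value $0$ at $x=-\rho$. A basic function stays basic when $x$ is multiplied by a non-zero constant.

\begin{lemma}[Weil]\label{weil}
Let $\Phi$ be basic, and let $y_1,\dots,y_J\in\Fpi$, with $y_1$ different from all the others. For every additive character $\xi$ of $\Fpi$,
\[
\Big|\sum_{x\in\Fpi}\xi(x)\prod_{j=1}^J\Phi(x+y_j)\Big|\le3J|\pi|^{1/2}.
\]
\end{lemma}

\begin{proof}
For odd $p$, the polynomial $\prod_j(x+y_j+\rho)$ has a simple root, and Weil's bound for mixed character sums \cite{weil} gives $J|\pi|^{1/2}$.

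For $p=2$, the summand is $\pm\psi_\pi$ of a rational function, namely a linear function plus $\sum_j\alpha/(x+y_j+\rho)$. This function has at least one and at most $J$ finite poles, all simple. Weil's bound for its sum over the non-poles is at most $2J|\pi|^{1/2}$ (see \cite{mm}). Our sum omits at most $J$ further terms.
\end{proof}

\begin{lemma}\label{factor}
If $F$ is good, then for all $v\in\G_m$,
\[
\mu(F+v^e)=\Phi_0(v)\Phi_1(v)\cdots\Phi_r(v).
\]
Here $\Phi_0$ is a basic function of $v\bmod\pi$, and for $i\ge1$ the function $\Phi_i$ takes values in $\{0,\pm1\}$ and depends only on $v\bmod C_i$.
\end{lemma}

\begin{proof}
For monic $X$ write $\Res(X,Y)=\prod_{X(\beta)=0}Y(\beta)$. This is a polynomial in the coefficients, is multiplicative in $X$, and depends only on $Y\bmod X$. If $Y$ is monic of degree $n$ and $n$ is invertible, then
\begin{equation}\label{disc}
\disc Y=(-1)^{n(n-1)/2}\,n^n\Res(Y'/n,Y).
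\end{equation}

Suppose first that $p$ is odd. Pellet's formula states that $\mu(Y)=(-1)^n\chi(\disc Y)$, where $\chi$ is the quadratic character of $\Fq$. By \eqref{disc} we can take $\Phi_i(v)=\chi(\Res(C_i,F+v^p))$, up to a constant sign. Choosing $\rho\in\Fpi$ with $\rho^p=F$, we get $\Phi_0(v)=\pm\chi_\pi(F+v^p)=\pm\chi_\pi(v+\rho)$.

Now let $p=2$. Let $\O$ be the ring of integers of the unramified extension of $\mathbf Q_2$ with residue field $\Fq$. A tilde denotes a lift to $\O[t]$ of the same degree, monic if the original is monic. The Stickelberger-Swan theorem \cite{swan} states that for squarefree $Y\in\M_n$, we have $\mu(Y)=(-1)^n$ if and only if $\disc\tilde Y$ is a square in $\O$. The roots of $\tilde Y$ lie in an unramified extension. So if $\disc\tilde Y$ is not a square, it lies in the square class that defines the unramified quadratic extension.

Choose a homomorphism $\chi:\O^\times\to\{\pm1\}$ equal to $-1$ on this class, and extend it by $0$ on $2\O$. Then $\mu(Y)=(-1)^n\chi(\disc\tilde Y)$ for all $Y\in\M_n$. Since $1+4x$ is the discriminant of $y^2-y-x$, we have
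\begin{equation}\label{chi}
\chi(1+4x)=(-1)^{\Tr(x\bmod2)}.
\end{equation}
In particular, $\chi$ depends only on the residue modulo $8$.

Fix $\tilde\pi$. We can choose $\tilde F$ so that $\tilde\pi\mid\tilde F'$. Indeed, $(tu^2)'=u^2$ in $\Fq[t]$, and these derivatives cover $\Fpi$ as $u$ ranges over $\G_{\deg\pi}$. By Nakayama's lemma, the derivatives of the polynomials of degree less than $n$ cover $\O[t]/(\tilde\pi)$. Since $\pi\mid F'$, any lift of $F$ can therefore be corrected by twice such a polynomial.

By Hensel's lemma $\tilde F'=n\tilde C_0\cdots\tilde C_r$. As $\tilde C_i$ is invertible modulo $\tilde\pi$ for $i\ge1$, we have $\tilde C_0=\tilde\pi\tilde\pi_1$, where $\tilde\pi_1$ is again a lift of $\pi$. The polynomial $\tilde Y=\tilde F+\tilde v^8$ satisfies $\tilde Y'\equiv\tilde F'\pmod8$. Hence \eqref{disc} gives the required product, up to a constant sign, with
\[
\Phi_i(v)=\chi\big(\Res(\tilde C_i,\tilde F+\tilde v^8)\big).
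\]
In any commutative ring, $x\equiv y\pmod 2$ implies $x^8\equiv y^8\pmod8$. Applying this in $\O[t]/(\tilde C_i)$, we see that $\Phi_i(v)$ depends only on $v\bmod C_i$.

It remains to identify $\Phi_0$. In the unramified extension of $\O$ with residue field $\Fpi$, let $\beta$ be a root of $\tilde\pi$, and let $\beta_1=\beta+2x$ be the root of $\tilde\pi_1$ congruent to it. Since $\tilde F'(\beta)=0$, we can write
\[
\tilde F(\beta+y)=a_0+a_2y^2+a_3y^3+\cdots.
\]
Here $a_2$ is a unit, because $\pi\nmid F^{[2]}$. The polynomial $\tilde F'(\beta+y)/y=2a_2+3a_3y+\cdots$ vanishes at $y=2x$. Reducing modulo $4$ gives $a_2\equiv a_3x\pmod2$, so $x$ is a unit too. Moreover
\[
\tilde Y(\beta_1)\equiv\tilde Y(\beta)+4a_2x^2\pmod8.
\]
Now $\Res(\tilde C_0,\tilde Y)$ is the norm to $\O$ of $\tilde Y(\beta)\tilde Y(\beta_1)$. If $\pi\mid F+v^8$, it is not a unit and $\Phi_0(v)=0$. Otherwise
\[
\tilde Y(\beta)\tilde Y(\beta_1)\equiv\tilde Y(\beta)^2\big(1+4a_2x^2/\tilde Y(\beta)\big)\pmod8.
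\]
Modulo $8$, the norm of $1+4z$ is $1$ plus $4$ times the trace of $z$. So \eqref{chi} gives $\Phi_0(v)=\psi_\pi(a_2x^2/(F+v^8))$. Choose $\alpha,\rho\in\Fpi$ with $\alpha^8=a_2x^2\neq0$ and $\rho^8=F$. Since $\psi_\pi(z^2)=\psi_\pi(z)$, we get $\Phi_0(v)=\psi_\pi(\alpha/(v+\rho))$.
\end{proof}

\begin{proposition}\label{cell}
Let $F$ be good, and let $b$ be monic of degree $\ell\le m/20$. For every $s\ge2$, the function $\phi(v)=\mu(F+(bv)^e)$ satisfies
\[
\|\phi\|_{U^s(\G_{m-\ell})}\le2q^{-cn/2^s}.
\]
\end{proposition}

\begin{proof}
Put $G=\G_{m-\ell}$ and $\phi_i(v)=\Phi_i(bv)$. Since $\deg b<\deg\pi$, the function $\phi_0$ is basic. For $i\ge1$, the function $\phi_i$ is invariant under the group $H_i$ of multiples of $C_i$ in $G$. We apply Lemma \ref{gowers}(4), and write $J=2^{s+r}$.

Each $H_i$ contains $C_i\G_{\lceil m/10\rceil}$, which injects into $\Fpi$. So each of $G,H_1,\dots,H_r$ has an image of size at least $q^{m/10}$ in $\Fpi$. Hence, for all but a proportion $Jq^{-m/10}$ of the tuples $\mathbf h$, no non-empty subsum of $h_1,\dots,h_{s+r}$ is divisible by $\pi$.

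For these tuples Lemma \ref{weil} applies, with the $y_j$ equal to the subsums and $y_1=0$. The indicator function of the image of $G$ in $\Fpi$ is an average of additive characters. Therefore
\[
\big|\E_{x\in G}\Delta_{h_1}\cdots\Delta_{h_{s+r}}\phi_0(x)\big|
\le\frac{3J|\pi|^{1/2}}{\min(|\pi|,q^{m-\ell})}\le3Jq^{-m/20},
\]
by Definition \ref{good}(1). Altogether $\|\phi\|_{U^s(G)}^J\le4Jq^{-m/20}$. The claim follows, since $r\le4e+1$ and $(4J)^{1/J}\le2$ for $J\ge4$.
\end{proof}

\section{A weight that detects good polynomials}\label{S5}

We need a weight on good polynomials which has no bias in long arithmetic progressions. We obtain it by counting divisors of $F'$ composed of large primes.

\begin{proposition}\label{weight}
There are a function $\gamma:\M_n\to[0,C]$ and a number $\kappa\ge c$ with the following properties.
\begin{enumerate}
\item $\gamma(F)$ depends only on $F'$.
\item Let $D\le n/(800e^2)$ be an integer, and let $d\ne0$ have degree at most $D$. Then $\gamma$ has average $\kappa$ on every coset of $d\,\G_{n-3D}$ in $\M_n$.
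\item All but $O(q^{n-m/10})$ of the $F$ with $\gamma(F)\ne0$ are good.
\end{enumerate}
\end{proposition}

Put $\theta=1-1/p$ and $\epsilon=1/(100e)$. Let $\B_0$ be the set of products of $4e$ distinct primes with degrees in the interval
\[
I=\Big[\frac{(\theta-2\epsilon)n}{4e},\frac{(\theta-\epsilon)n}{4e}\Big]\subset\Big[\frac m{10},\frac m4\Big].
\]
The sum of $1/|\pi|$ over these primes is $\gg1$, and each term is $o(1)$. Hence $\sum_{B\in\B_0}1/|B|\gg1$. Also, a non-zero polynomial of degree less than $n$ has $O(1)$ divisors in $\B_0$.

Put $n_1=\lceil(1-\epsilon/2)n\rceil$. Let $\B$ be the set of $B\in\B_0$ such that $u\mapsto u'\bmod B$ maps $\G_{n_1}$ onto $\Fq[t]/(B)$.

\begin{lemma}\label{regular}
We have $\sum_{B\in\B}1/|B|\gg1$.
\end{lemma}

\begin{proof}
Let $B\in\B_0$ have degree $\nu$, and let $X_j$ be the image of $\G_{pj}$ under $u\mapsto u'\bmod B$. Since $(tu^p)'=u^p$ and $B$ is squarefree, the union of the $X_j$ is all of $\Fq[t]/(B)$. Also $X_{j+1}=X_1+t^pX_j$, so the sequence becomes constant as soon as two consecutive terms agree. Thus $\dim X_j$ increases strictly until it reaches $\nu$.

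Put $j_0=\lfloor(\nu-\sqrt n)/(p-1)\rfloor$, so that $pj_0\le\nu/\theta\le(1-\epsilon)n$. The derivatives of the elements of $\G_{pj_0}$ form a space $V$ of dimension $(p-1)j_0$. Suppose that $B$ divides no non-zero element of $V$. Then $\dim X_{j_0}\ge\nu-\sqrt n-p$, and so $\dim X_j=\nu$ for $j=j_0+\lceil\sqrt n\rceil+p$. As $pj\le n_1$, we get $B\in\B$.

For each $\nu$, the number of remaining $B$ is $O(|V|)=O(q^{\nu-\sqrt n})$. Together they contribute $O(nq^{-\sqrt n})$ to $\sum_{B\in\B_0}1/|B|$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{weight}]
Define
\[
\gamma(F)=\#\{B\in\B:B\mid F'\},\qquad\kappa=\sum_{B\in\B}\frac1{|B|}.
\]
As $p\nmid n$, we have $F'\ne0$, so $\gamma$ is bounded. By Lemma \ref{regular} we have $\kappa\gg1$. Property (1) is clear.

For (2), note that $(p+2)D\le2eD\le\epsilon n/4$, so $d\,\G_{n-3D}$ contains $d^p\G_{n_1}$. Every $B\in\B$ is coprime to $d$, because $D<m/10$. Since $(d^pu)'=d^pu'$, the linear map $F\mapsto F'\bmod B$ is surjective on $d\,\G_{n-3D}$. So on each coset the condition $B\mid F'$ holds with probability exactly $1/|B|$.

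For (3), suppose that $B=\pi_1\cdots\pi_{4e}\in\B$ divides $F'$.

Let $p$ be odd, and write $F'=nAB$. Then $\deg A\le n/p+2\epsilon n\le11m/10$. If $A$ has a prime factor of degree greater than $4m/5$, take it as $\pi$. The factors $\pi_1,\dots,\pi_{4e},A/\pi$ then show that $F$ is good.

Otherwise $A=A_1A_2$, with both degrees at most $4m/5$. This is trivial if $\deg A\le4m/5$. If not, $A$ has a divisor $A_1$ with degree in $[2m/5,4m/5]$: either a single prime, or a product of primes of degree less than $2m/5$, collected one at a time. At most $11$ of the $4e\ge12$ primes $\pi_i$ divide $A$. Take one that does not as $\pi$. The other $\pi_i$, together with $A_1$ and $A_2$, show that $F$ is good.

Let $p=2$. Then $F'$ is a square, so $F'=A^2B^2$ with $\deg A\le2\epsilon n<m/10$. In particular $A$ is coprime to $B$. The factorization $\pi_1^2\cdots\pi_{4e}^2A^2$ shows that $F$ is good, unless $\pi_1\mid F^{[2]}$. For a prime $\pi$ with degree in $I$, a random $F\in\M_n$ is uniform modulo $\pi^3$. As $\pi$ is separable, $(F,F',F^{[2]})$ is then uniform in $\Fpi^3$. So the proportion of exceptional $F$ is at most $\sum_{\deg\pi\ge m/10}|\pi|^{-2}\ll q^{-m/10}$.
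\end{proof}

\section{Uniformity of the M\"obius function}\label{S6}

Let $N$ be large. Choose $\ell$ to be $\lfloor N/(1000e^4)\rfloor$ or the next integer, so that $n=N+\ell$ is not divisible by $p$. Let $m,\gamma,\kappa$ be as above. The letter $b$ ranges over $\P_\ell$. Put
\[
H_b=\{b^{e-1}v^e:v\in\G_{m-\ell}\}.
\]
This is a subgroup of $\G_N$. Since
\begin{equation}\label{dilate}
b(f+b^{e-1}v^e)=bf+(bv)^e,
\end{equation}
the function $f\mapsto\gamma(bf)$ on $\M_N$ is $H_b$-invariant. The groups $H_b$ vary enough with $b$ to make the average of these functions nearly constant.

\begin{lemma}\label{variance}
We have $\E_{f\in\M_N}|\E_b\gamma(bf)-\kappa|^2\ll q^{-cN}$.
\end{lemma}

\begin{proof}
Put $\phi_b(f)=\gamma(bf)-\kappa$, and identify $\M_N$ with $\G_N$ by translation. For a character $\xi$ of $\G_N$, let $X(\xi)$ be the set of $b$ such that $\xi$ is trivial on $H_b$. Then $\widehat{\phi_b}(\xi)=0$ for $b\notin X(\xi)$.

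Let $S=\Fq[t^e]$ be the ring of $e$-th powers, and let $L$ be its field of fractions. The elements $1,t,\dots,t^{e-1}$ form a basis of $\Fq[t]$ over $S$, and of $\Fq(t)$ over $L$.

\emph{Case 1: the elements $b^{e-1}$ with $b\in X(\xi)$ span $\Fq(t)$ over $L$.}
Choose a basis $b_1^{e-1},\dots,b_e^{e-1}$ among them. Its coordinate matrix has entries in $S$, of degree at most $(e-1)\ell$ in $t$. Its determinant $d_0$ is non-zero and has degree at most $e(e-1)\ell$. Put $D=e^2\ell\le n/(800e^2)$. By Cramer's rule, for every $u\in\G_{n-3D}$,
\[
d_0u=\sum_{i=1}^es_ib_i^{e-1},\qquad s_i\in S,\quad\deg s_i<n-2D\le e(m-\ell).
\]
The $i$-th term lies in $H_{b_i}$, so $\xi$ is trivial on $d_0\G_{n-3D}$. For every $b\in\P_\ell$, Proposition \ref{weight}(2) with $d=bd_0$ shows that $\phi_b$ has average zero on each coset of this group. Hence $\widehat{\phi_b}(\xi)=0$ for all $b$.

\emph{Case 2: these elements do not span.}
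Then some non-zero $L$-linear form $\lambda$ satisfies $\lambda(b^{e-1})=0$ for all $b\in X(\xi)$. The function $y\mapsto\lambda(y^{e-1})$ is a polynomial of degree $e-1$ in the $e$ coordinates of $y$. It is non-zero, because its value at $y=1/x$ is $x^{-e}\lambda(x)$. As $y$ runs over $\G_{\ell+1}$, its coordinates run independently over sets of size at least $q^{\lfloor\ell/e\rfloor}$. The Schwartz-Zippel lemma gives $|X(\xi)|\ll q^{\ell-\ell/e}$. By the Cauchy-Schwarz inequality,
\[
|\E_b\widehat{\phi_b}(\xi)|^2\ll\ell q^{-\ell/e}\,\E_b|\widehat{\phi_b}(\xi)|^2.
\]

This bound therefore holds for all $\xi$. Sum over $\xi$, and use Parseval's identity and the boundedness of $\phi_b$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mobius}]
For the upper bound we may assume that $N$ is large, since $\|\mu\|_{U^s}\le1$. As $\mu(f)=-\mu(bf)+1_{b\mid f}\,\mu(f)$, we have
\[
\kappa\mu(f)=-\E_b\,\mu(bf)\gamma(bf)+\E_b\,1_{b\mid f}\,\mu(f)\gamma(bf)-\mu(f)\big(\E_b\gamma(bf)-\kappa\big).
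\]
The last two terms are bounded. Their $L^1$ norms are $O(q^{-\ell})$ and, by Lemma \ref{variance}, $O(q^{-cN})$. By Lemma \ref{gowers}(1), their $U^s$ norms are $O(q^{-cN/2^s})$.

For the first term, fix $b$ and put $\psi(f)=\mu(bf)\gamma(bf)$. If $\gamma(bf)=0$, then $\psi$ vanishes on $f+H_b$. If $bf$ is good, then \eqref{dilate} and Proposition \ref{cell} give $\|\psi\|_{U^s(f+H_b)}\ll q^{-cn/2^s}$. By Proposition \ref{weight}(3), the remaining $f$ form a proportion $O(q^{\ell-m/10})=O(q^{-m/20})$ of $\M_N$. By Lemma \ref{gowers}(2),
\[
\|\psi\|_{U^s(\M_N)}^{2^s}\le C^{2^s}q^{-cN}.
\]
The upper bound now follows from the triangle inequality, since $\kappa\gg1$.

For the lower bound, keep only the term $h=0$ in the identity $\|\mu\|_{U^s}^{2^s}=\E_h\|\Delta_h\mu\|_{U^{s-1}}^{2^{s-1}}$. This term is at least $q^{-N}(\E\mu^2)^{2^{s-1}}$, and $\E\mu^2\ge1-1/q\ge1/2$.
\end{proof}

\section{The truncated divisor sum}\label{S7}

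For each prime $\pi$ let $x_\pi$ be uniformly distributed in $\Fpi$, independently for different $\pi$, and put
\[
I_\pi=\{P\in\G_k:1+Px_\pi=0\text{ in }\Fpi\}.
\]
This set is empty if $x_\pi=0$, and otherwise it is the intersection of $\G_k$ with a non-zero residue class. Therefore
\begin{equation}\label{local}
|I_\pi|\le\max\Big(1,\frac K{|\pi|}\Big),\qquad
\Pr(I_\pi\ne\emptyset)=\frac{\min(K,|\pi|)-1}{|\pi|}.
\end{equation}

Let $f\in\P_N$. Suppose that $d$ is squarefree, has degree at most $2(K-1)R$, and is composed of primes of degree at most $R$. Since $2(K-1)R\le N-k+1$, the residue $g/f$ is uniform modulo $d$. So the sets $\{P:\pi\mid f+Pg\}$, for $\pi\mid d$, have the same joint distribution as the $I_\pi$. Both proofs below start from this observation.

\begin{lemma}\label{moment}
Let $\sigma(f)$ be the number of squarefree divisors of $f$ of degree at most $R$. For every $f\in\P_N$,
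\[
\E_g\prod_{P\ne0}\sigma(f+Pg)^2\le N^{O(K)}.
\]
\end{lemma}

\begin{proof}
Expand the $2(K-1)$ divisor sums, and express each term by means of the $I_\pi$. Then enlarge the sums to all squarefree products of primes of degree at most $R$. This gives the upper bound $\prod_{\deg\pi\le R}\E\,4^{|I_\pi|}$. By \eqref{local}, each factor is at most $\exp(3K/|\pi|)$. Finally $\sum_{\deg\pi\le R}1/|\pi|\le1+\log R$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{GY}]
In the variables $\mathbf u=(u_P)_{P\ne0}$, consider the power series
\[
Z(\mathbf u)=\prod_\pi Z_\pi(\mathbf u)=\sum_{\mathbf j}z(\mathbf j)\prod_{P\ne0}u_P^{j_P},\qquad
Z_\pi(\mathbf u)=\E\prod_{P\in I_\pi}\big(1-u_P^{\deg\pi}\big).
\]
Expanding the divisor sums, we find
\begin{equation}\label{trunc}
\E_g\prod_{P\ne0}\Lambda_R(f+Pg)=\sum_{\max j_P\le R}z(\mathbf j)\prod_{P\ne0}(-j_P).
\end{equation}
The Euler product of the zeta function reads $\prod_\pi(1-u^{\deg\pi}/|\pi|)=1-u$. Hence $Z(\mathbf u)=W(\mathbf u)\prod_{P\ne0}(1-u_P)$, where
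\[
W=\prod_\pi W_\pi,\qquad W_\pi(\mathbf u)=Z_\pi(\mathbf u)\prod_{P\ne0}\Big(1-\frac{u_P^{\deg\pi}}{|\pi|}\Big)^{-1}.
\]
By \eqref{local}, $W(1,\dots,1)=\Sk$.

Let $|u_P|\le q^{1/4}$ for all $P$. If $|\pi|>4K^2$, then $Z_\pi=1-\sum_{P\neq0}u_P^{\deg\pi}/|\pi|$, and the sum has modulus at most $K|\pi|^{-3/4}<1/2$. So $\log W_\pi=O(K^2|\pi|^{-3/2})$. For the other primes, the trivial bound is $|W_\pi|\le(6|\pi|)^K$, and $\sum_{|\pi|\le4K^2}\log(6|\pi|)\ll K^2$. Thus the product $W$ converges uniformly on this polydisc, and $|Z|\le\exp(O(K^3))$ there. Cauchy's estimate gives
\[
|z(\mathbf j)|\le\exp(O(K^3))\,q^{-\sum_Pj_P/4}.
\]
Removing the condition $\max j_P\le R$ in \eqref{trunc} therefore costs at most $\exp(O(K^3))q^{-R/8}$. The completed sum is the value of $\prod_{P\ne0}(-\partial/\partial u_P)Z$ at $(1,\dots,1)$, which is $W(1,\dots,1)=\Sk$.

It remains to bound $\Sk$ from below. Its factor at $\pi$ is always at least $1/|\pi|$, and it is at least $\exp(-K^2/|\pi|^2)$ when $|\pi|>2K$. Since $\sum_{|\pi|\le2K}\log|\pi|\ll K$ and $\sum_{|\pi|>2K}|\pi|^{-2}\ll1/K$, we get $\Sk\ge\exp(-O(K))$.
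\end{proof}

\section{The comparison theorem}\label{S8}

We first treat correlations of $\Lambda_0-\Lambda_R$ with bounded functions.

\begin{proposition}[Generalized von Neumann]\label{gvn}
Let $P_0\in\G_k$, and let $\phi_P:\M_N\to[-1,1]$ for $P\ne P_0$. Then
\[
\Big|\E_{f\in\M_N}\E_g\,(\Lambda_0-\Lambda_R)(f+P_0g)\prod_{P\ne P_0}\phi_P(f+Pg)\Big|\le N^{O(K)}q^{-cR/2^K}.
\]
\end{proposition}

\begin{proof}
After the substitution $f\mapsto f-P_0g$ we may assume that $P_0=0$. Proper prime powers contribute $\|\Lambda-\Lambda_0\|_1\ll q^{-N/2}$, so we may replace $\Lambda_0$ by $\Lambda$. The average then equals
\[
-\sum_{R<j\le N}j\,\E_{b\in\M_{N-j}}\Big(\E_{a\in\M_j}\E_g\,\mu(a)\prod_{P\ne0}\phi_P(ab+Pg)\Big).
\]
Fix $j$ and $b$, and note that $j>R\ge kK$. Let $Q=\prod_{P\ne0}P$, of degree at most $(k-1)K$. For any $y_P\in\G_{j-kK}$, the ranges of $a$ and $g$ are invariant under the translations
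\[
a\mapsto a+Q\sum_{P\ne0}y_P,\qquad g\mapsto g-b\sum_{P\ne0}\frac QP\,y_P.
\]
After these translations, $ab+Pg$ does not depend on $y_P$. Average over the $y_P$, and apply \eqref{box} on the group $H=Q\G_{j-kK}$. The inner average is then at most $\max_a\|\mu\|_{U^{K-1}(a+H)}$ in modulus. The index of $H$ in $\G_j$ is $K^K$. By Lemma \ref{gowers}(3) and Theorem \ref{mobius},
\[
\|\mu\|_{U^{K-1}(a+H)}\le\|\mu\|_{U^{K}(a+H)}\ll K^Kq^{-cj/2^K}.
\]
Summing over $j$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{comparison}]
Remove the absolute value by means of a function $\phi_0:\M_N\to\{0,\pm1\}$ supported on $\P_N$, and extend the average to $\M_N$. This costs a factor of at most $2N$. Replacing $\Lambda_0$ by $\Lambda_R$ in one factor at a time, we are left with $K-1$ expressions
\[
\E_{f\in\M_N}\E_g\,\phi_0(f)\,(\Lambda_0-\Lambda_R)(f+P_0g)\prod_{P\ne0,P_0}\phi_P(f+Pg),
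\]
where $P_0\neq0$ and each $\phi_P$ with $P\neq0$ is $\Lambda_0$ or $\Lambda_R$. Both functions are bounded in modulus by $N\sigma$, and $1\le\sigma\le2^N$.

For each $P\ne0,P_0$, split $\phi_P$ into $N+1$ pieces according to the condition $2^{i_P}\le\sigma<2^{i_P+1}$. Let $T\ge1$. There are at most $(N+1)^K$ choices of pieces with $\prod_P2^{i_P}\le T$. For each of them the product of the supremum norms is at most $(2N)^KT$. By Proposition \ref{gvn}, they contribute at most $N^{O(K)}Tq^{-cR/2^K}$ in total.

The other choices have disjoint supports, on which $\prod_{P\ne0}\sigma(f+Pg)>T$. By Lemma \ref{moment}, they contribute at most
\[
\frac{2N^K}{T}\,\E_{f\in\M_N}|\phi_0(f)|\,\E_g\prod_{P\ne0}\sigma(f+Pg)^2\le\frac{N^{O(K)}}T.
\]
The choice $T=q^{cR/2^{K+1}}$ proves the theorem.
\end{proof}

\end{document}
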